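# Pinned distances in the plane up to a quasi-polylogarithmic factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every set of $n$ points in the plane contains a point that determines at least $n\exp(-O((\log\log n)^4))$ distinct distances, and that all but $o(n)$ of its points do so. Erdős conjectured the order $n/\sqrt{\log n}$. The best previous bound was $n^{1-o(1)}$, with no rate.

## 1. Introduction

Erdős [3] asked how often one distance can occur among $n$ points in the plane, and how few distinct distances the points can determine. Pach, Raz and Solymosi [12] describe both questions and approach the first through the structure of nearly extremal configurations. Guth and Katz [5] nearly settled the second with the lower bound $cn/\log n$. Their theorem does not address Erdős's stronger *pinned* conjecture, that some single point determines at least $cn/\sqrt{\log n}$ distances. The square grid shows that this would be best possible.

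For the pinned problem, Solymosi and Tóth [15] obtained the exponent $6/7$, and Katz and Tardos [7] obtained $0.8641$. In September 2026, OpenAI [10] proved that for each fixed $\epsilon>0$, all but $o(n)$ points determine at least $n^{1-\epsilon}$ distances. That proof uses limiting arguments and gives no rate. A companion paper [11] proves a power saving for unit distances, superseding the conditional bound of [12].

We reduce the loss in the pinned problem to
$$F(n)=\exp\big(A(\log\log n)^4\big),$$
where $A$ is a sufficiently large absolute constant.

**Theorem 1.** *Let $P\subset\mathbb R^2$ have $n\ge3$ points. For every $t\ge1$, at most $tF(n)$ points of $P$ determine at most $t$ distinct distances to the other points. In particular, some point determines at least $n/F(n)$ distances, and all but $n/F(n)$ points determine at least $n/F(n)^2$ distances.*

**Theorem 2.** *There is an absolute $c>0$ such that every set $P\subset\mathbb R^2$ of $n\ge3$ points has at least $cn^2$ ordered pairs $x\ne y$ for which the circle centred at $x$ through $y$ contains at most $F(n)$ points of $P$.*

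To deduce Theorem 1, suppose that $m\ge3$ points each determine at most $t$ distances. Theorem 2, applied to these points, gives $cm^2\le mtF(m)$. Now enlarge $A$.

We do not reach the conjectured order $n/\sqrt{\log n}$, and we do not improve the unit distance bound.

**Method.** Place $P$ in a number field. By the product formula, the discs at all places cover every pair of points equally often. Hence a random pair in $P$ is a random pair in a random disc. Passing to that disc loses points from the circles, at a rate $\tau$. It shrinks $P$ substantially at a rate $\Xi$. The main task is to bound $\tau$ by a constant multiple of $\Xi$, up to small errors.

The rate $\tau$ is controlled by the logarithmic greatest common divisor of the coordinates of $y-y'$, where $y,y'$ lie on one of the circles. A determinant sieve shows that these divisors are controlled by $\Xi$ on dense graphs of pairs. The graphs we need are dense unless the bisectors of the pairs $y,y'$ are symmetry axes of large subsets of $P$. A separate argument removes those bisectors.

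**Credit.** The use of the product formula in this problem comes from [10]. Lemmas 3 and 7, and the tail estimate in Lemma 8, are versions of estimates there. Lemma 12 is a quantitative replacement for the limiting arguments there. Lemma 7 is also a form of Gallagher's larger sieve [4], and Lemma 9 resembles an extraction step in [11]. The main new ingredients are Propositions 5 and 6 and Lemma 11. They draw on the determinant method [1, 6], the prime-power argument for points of small height [2, 14], and the use of bisectors in [8, 9]. No result of [10] or [11] is assumed.

We write $X\lesssim Y$ if $X$ is at most an absolute constant times $Y$. We put $t^\pm=\max(\pm t,0)$.

## 2. Discs and heights

Identify the plane with $\mathbb C$. By the transfer principle for real closed fields, a finite configuration can be replaced by one with algebraic coordinates and the same equalities and inequalities between distances. So assume $P\subset K=K_0(i)$, where $K_0$ is a real number field. No constant below depends on $K$.

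For each place $v$ of $K$, let $|\cdot|_v$ extend a standard absolute value on $\mathbb Q$. **Every sum $\sum_v$ carries the weights $[K_v:\mathbb Q_v]/[K:\mathbb Q]$.** Thus $\sum_v\log|t|_v=0$ for $t\neq0$, and $h(t)=\sum_v\log^+|t|_v$ is the absolute height. The height of a value of a fixed rational function over $\mathbb Q$ is $\lesssim 1$ plus the heights of its arguments.

Put $\iota_v=1$ at archimedean places and $\iota_v=0$ elsewhere, so that $\sum_v\iota_v=1$. Define the place $\bar v$ by $|t|_{\bar v}=|\bar t|_v$. The squared distance is $(y-x)(\bar y-\bar x)$, so
$$\log|y-x|_v+\log|y-x|_{\bar v}\quad\text{is constant on each circle centred at }x.\tag{1}$$

We put a measure, called *weight*, on closed $v$-discs. A disc remembers its place and its radius.

- At a finite place, the discs of each radius $r>0$ partition $K$. Use counting measure times $dr/r$.
- At an archimedean place, embed $K$ in $\mathbb C$. Use area measure on the centre, divided by $\pi r^2$, times $dr/r$.

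Weights at different places are combined by $\sum_v$. They are invariant under invertible affine maps of $K$.

The $v$-discs containing a point $x$ are parametrized by $\log r$, with Lebesgue measure, and an independent random offset of the centre. They satisfy
$$\{y:|y-x|_v\le e^{-Z}r\}\subset B\subset\{y:|y-x|_v\le2^{\iota_v}r\},\tag{2}$$
where $Z\ge0$ depends only on the offset and has mean $O(\iota_v)$.

For $x\ne y$, let $H_v(x,y;z)$ be the weight of the $v$-discs that contain $x,y$ but not $z$. Put $H=\sum_vH_v$. By (2),
$$H_v(x,y;z)=\log^+\Big|\frac{z-x}{y-x}\Big|_v+O(\iota_v),\qquad H(x,y;z)=h\Big(\frac{z-x}{y-x}\Big)+O(1).\tag{3}$$

Among any $M$ complex numbers, a closest pair $x,y$ and some $z$ satisfy $|z-x|\ge\frac12(\sqrt M-1)|y-x|$, by disc packing. Hence at each archimedean place,
$$\text{every set of }M\ge3\text{ points contains a triple with }H_v\ge\tfrac12\log M-O(1).\tag{4}$$

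A *block* is a disc $B$ with $2\le|B\cap P|<|P|$. The blocks have finite total weight, by (3). Integrals are over blocks unless otherwise stated.

**Lemma 3.** *The weight $W$ of the blocks containing two distinct points $x,y\in P$ does not depend on the pair.*

*Proof.* By (2) and invariance under similarities, the $v$-discs of radius at most $R$ containing $x,y$ have weight
$$\log R-\log|x-y|_v-c\,\iota_v+o(1)\qquad(R\to\infty),$$
with $c$ absolute. Subtract the weight of those containing all of $P$, which is independent of the pair. Let $R\to\infty$, sum over $v$, and apply the product formula. ∎

The only incidence theorem we use is due to Raz, Sharir and de Zeeuw.

**Lemma 4.** *Any $n$ points on an irreducible curve $\gamma\subset\mathbb C^2$ of degree $d\ge4$ determine at most $d^{O(1)}n^{11/6}$ collinear triples of distinct points.*

*Proof.* The bound $O_d(n^{11/6})$ is proved in [13, §6], where it is noted that the dependence on $d$ follows from the main theorem of that paper. Here is the deduction.

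Collinearity cuts out a surface of degree $O(d^3)$ in $\gamma^3$. Each component other than the three diagonals dominates every pair of factors. Apply a generic linear projection to each factor. Such a component then maps onto an irreducible surface in $\mathbb C^3$ whose equation has degree $O(d^3)$ and involves all three variables.

By [13, Theorem 1.1], this equation either has $d^{O(1)}n^{11/6}$ zeros on every product of three $n$-sets, or is equivalent near a generic point to $\varphi_1(x)+\varphi_2(y)+\varphi_3(z)=0$ with invertible analytic $\varphi_i$. In the second case, arithmetic progressions give $3m$ points on $\gamma$ with $\gtrsim m^2$ collinear triples, for every $m$. This contradicts the bound $O_d(m^{11/6})$. ∎

## 3. Reduction to two propositions

Let $\delta\in(0,1/100)$ be the absolute constant fixed in Lemma 12. Let $\theta>0$ be a sufficiently small absolute constant, and let $N$ be large in terms of $\theta$. **In Sections 4–8, implied constants do not depend on $\theta$ or $N$.** Put
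$$L=\log\log N,\qquad\varepsilon=\frac{\delta}{30L},\qquad\sigma=\frac\theta L,\qquad\Delta=\frac{L^3}{\theta^2}.$$

A *system* is a finite set $P\subset K$ together with, for each $x\in P$, a partition of $P\setminus\{x\}$ into *classes*, each contained in a circle centred at $x$. Write $C(x,y)$ for the class containing $y$. Subsets inherit systems by intersection.

Given $k\ge e^\Delta$, call a class, and the pairs $(x,y)$ belonging to it, *rich* if it has more than $k$ points. Put
$$\phi(j)=\min\big(1,\Delta^{-1}\log^+(j/k)\big).$$
For $B\subset P$ with $|B|\ge2$, let $\Phi(B)$ be the average of $\phi(|C(x,y)\cap B|)$ over ordered pairs of distinct points of $B$. Put
$$\Psi(B)=\Phi(B)-\varepsilon\log\log|B|.$$
The system is *$k$-stable* if $|P|\le N$, $\Phi(P)\ge1-\delta$, and $\Psi(B)\le\Psi(P)$ for all such $B$.

For a line $\ell$, let $R_P(\ell)$ count the points of $P$ whose reflections in $\ell$ belong to $P$. Points on $\ell$ are included.

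**Proposition 5.** *Every $k$-stable system $P$ with $n$ points has a subset $P^0$ of size at least $(1-\varepsilon)n$ with the following property. Call a pair of distinct points red if its perpendicular bisector $\ell$ has $R_{P^0}(\ell)\ge n^\sigma$. Then there are at most $\varepsilon n^2$ rich pairs $(x,y)$ such that $y\in P^0$ and $y$ lies in a red triangle inside $C(x,y)$.*

**Proposition 6.** *Every $k$-stable system $P$ with $n$ points has a rich class $C$ in which more than $e^{-\Delta}|C|^2$ ordered pairs of distinct points have a bisector $\ell$ with $R_P(\ell)\ge n^{2\sigma}$.*

*Proof of Theorem 2.* Bounded sets are covered by enlarging $A$. So let the set have $N$ points, with its circles as classes. Put $J=\lceil3L/2\rceil$ and $k_j=e^{(6(J-j)+1)\Delta}$. Since $k_0e^\Delta\le\exp(13\theta^{-2}L^4)$, it suffices to get a contradiction when at least a fraction $1-\delta/2$ of the pairs lie in classes of size at least $k_0e^\Delta$.

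We construct $k_j$-stable systems $P_j$, for $0\le j\le J$, such that
$$\Psi(P_j)\ge1-\delta/2-\varepsilon L-5j\varepsilon,\qquad|P_{j+1}|<|P_j|^{1/2}.$$
The first inequality implies $\Phi(P_j)\ge1-\delta$, because $\Phi\ge\Psi-\varepsilon$. For $P_0$, take a subset maximizing $\Psi$.

Given $P_j$, apply Proposition 5 and put $m=\lceil k_{j+1}e^\Delta\rceil$. From each rich class centred in $P^0$, delete the points outside $P^0$ and the points in red triangles.

While at least $me^{4\Delta}$ points of the class remain, we can extract $m$ of them spanning at most $e^{-4\Delta}m^2$ ordered red pairs. Indeed, if a vertex has $m$ red neighbours, these span no red pair. Otherwise a random $m$-subset satisfies the bound in expectation. The number of points left over is less than $2k_je^{-\Delta}$, which is at most an $\varepsilon$ fraction of the class.

Make a new system on $P^0$ from the extracted sets and singletons. At most $4\varepsilon|P_j|^2$ rich pairs were lost. So its value of $\Psi$, with parameter $k_{j+1}$, is at least $\Psi(P_j)-5\varepsilon$. Let $P_{j+1}$ be a subset maximizing this new $\Psi$. It is $k_{j+1}$-stable.

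Each rich class $C$ of $P_{j+1}$ has $|C|\ge me^{-\Delta}/2$, so it spans at most $e^{-\Delta}|C|^2$ ordered red pairs. If $|P_{j+1}|\ge|P_j|^{1/2}$, every pair counted in Proposition 6 would be red, which is impossible. This completes the construction.

Finally, $\log|P_J|\le2^{-J}e^L<1$, whereas $|P_J|>k_J$. This is the required contradiction. ∎

## 4. Estimates for a stable system

From now on, $P$ is $k$-stable and has $n$ points. Since $n>k\ge e^\Delta$, we have $n^\sigma\ge e^{L^2}$. Thus $n^{-\sigma/2}$ and $k^{-1/2}$ are smaller than every fixed power of $e^{-L}$.

Write $\mu_X$ for the uniform probability measure on $X$, and put $\mu=\mu_P$. The symbol $\mathbb E$ refers to a uniform ordered pair $(x,y)$ of distinct points, its class $C=C(x,y)$, and a uniform point $y'\in C$. Each of $x,y,y'$ has law $\mu$.

For a block $B$, put $\beta=\mu(B)$, and let $p(B)$ be the probability that $x,y\in B$. Then $\beta^2/2\le p(B)\le\beta^2$. Call $B$ *small* if $\beta<\beta_0:=n^{-\sigma/2}$. Define
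$$\lambda=\int p(B)(1-\beta),\qquad\Lambda(\eta)=\int_{\beta\ge\eta}\beta^2(1-\beta)\le2\lambda,\qquad\omega=e^{-10L}\lambda,$$
$$\xi(a)=\int_{B\ni a,\ B\text{ small}}\beta,\qquad\Xi=\mu(\xi)=\int_{B\text{ small}}\beta^2,\qquad\tau=\mathbb E\big[1_{\rm rich}H(x,y;y')\big].$$
The number $\lambda$ is the average of $H$ over triples from $P$, so (4) gives $\lambda\gtrsim1$. The quantity $\omega$ will absorb errors.

### 4.1 Degrees, heights and local scales

Deleting a point from a class of size $j\ge2$ lowers the total value of $\phi$ on its other members by $(j-1)(\phi(j)-\phi(j-1))\le1/\Delta$. Stability gives $\Phi(P\setminus\{a\})\le\Phi(P)$. Hence the values of $\phi$ on ordered pairs involving $a$ sum to at least $(n-1)(2\Phi(P)-1/\Delta)$. Therefore
$$\text{each point belongs to at most }3\delta n\text{ ordered pairs that are not rich.}\tag{5}$$

Choose $a\ne b$ such that the average of $H(a,b;\cdot)$ is at most $\lambda$. Normalize by the similarity $z\mapsto(z-a)/(b-a)$. By (3), nine tenths of the points now have height $\lesssim\lambda$. Each point is the centre of at most $n/k$ rich classes, so by (5) one of these classes contains three such points. The centre is a fixed rational function of these three points and their conjugates. Consequently,
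$$h(a)\lesssim\lambda\ \text{ for all }a\in P,\qquad H\lesssim\lambda\ \text{ for all triples from }P.\tag{6}$$

Let $r_v$ be the least radius of a $v$-disc with $\mu(B)>1/2$, and let $o_v$ be a centre of such a disc. Put
$$\alpha_v(a,b)=\log\frac{|a-b|_v}{r_v},\qquad g_v(a)=\log^+\frac{|a-o_v|_v}{r_v},\qquad g=\sum_vg_v.$$
By (2), $g_v(a)$ is at most $O(\iota_v)$ plus the weight of the $v$-discs with $\mu(B)>1/2$ that omit $a$. With the triangle inequality, this gives
$$\alpha_v^+(a,b)\le g_v(a)+g_v(b)+O(\iota_v),\qquad\mu(g)\lesssim\Lambda(1/2)+1.\tag{7}$$
At least half of the points satisfy $|a|_v\ge r_v$. So (6) gives
$$\sum_v\log^+r_v\lesssim\lambda,\qquad\sum_v\alpha_v^-(a,b)\lesssim\lambda\quad(a\ne b).\tag{8}$$

### 4.2 Equidistribution

**Lemma 7.** *If $\nu$ is a probability measure on $P$ with all atoms at most $n^{-\sigma}$, then*
$$\mathcal D(\nu):=\int_{\max(\beta,\nu(B))\ge\beta_0}(\nu(B)-\beta)^2\lesssim\nu(\xi)+\omega.$$

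*Proof.* Put $d=\nu-\mu$. Let $W_a$ be the weight of the blocks that contain $a$ and are not small. Since $\sum_ad(a)=0$, Lemma 3 gives
$$\int_{\beta\ge\beta_0}d(B)^2+\int_{\beta<\beta_0}\ \sum_{a\ne b\in B\cap P}d(a)d(b)=\sum_ad(a)^2(W_a-W).$$

Fix $b\ne a$. The difference $W_a-W$ is at most the weight of the blocks with $\beta\ge\beta_0$ that contain $a$ but not $b$. Averaging $H(a,a';b)\lesssim\lambda$ over $a'$ shows that this weight is $\lesssim\lambda/\beta_0$. The right side is therefore $\lesssim n^{-\sigma}\lambda/\beta_0\lesssim\omega$.

For a small block, the inner sum is at least $\sum_{a\ne b\in B\cap P}\nu(a)\nu(b)-2\nu(B)\beta$. The first term is nonnegative, and is at least $\nu(B)^2/2$ when $\nu(B)\ge\beta_0$. The subtracted term integrates to $2\nu(\xi)$. ∎

We will use the function $\psi(t)=\min(1,(3t-1)^+)$. For $s,t\in[0,1]$ it satisfies
$$|\psi(s)-\psi(t)|\lesssim(s-t)^2+|s-t|\,1_{[1/4,3/4]}(t).\tag{9}$$

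### 4.3 Passing to a block

Put $G=\int p(B)\big(\Phi(P)-\Phi(B\cap P)\big)$. By stability, the integrand is nonnegative.

**Lemma 8.** *We have*
$$\frac{\theta}{L^2}(\Xi+\omega)\lesssim G\lesssim\frac1\Delta\min(\lambda,\ L\tau+\omega).$$

*Proof.* Stability gives $\Phi(P)-\Phi(B\cap P)\ge\varepsilon\log(1/\beta)/\log n$. This is at least $\varepsilon\sigma/2$ on small blocks, and at least $\varepsilon e^{-L}(1-\beta)$ on all blocks. The lower bound follows.

For the upper bound, write $u=\mu_C(B)$. By Lemma 3,
$$G=\mathbb E\int_{B\ni x,y}\big(\phi(|C|)-\phi(|C\cap B|)\big)\le\frac1\Delta\,\mathbb E\Big[1_{\rm rich}\int_{B\ni x}u\log\frac1u\Big].$$
Also $\tau=\mathbb E[1_{\rm rich}\int_{B\ni x}u(1-u)]\lesssim\lambda$, and
$$u\log\frac1u\le2u(1-u)+\int_0^{1/2}u1_{u<\eta}\,\frac{d\eta}\eta.$$
For $\eta\le1/2$, put $T(\eta)=\mathbb E[1_{\rm rich}\int_{B\ni x}u1_{u<\eta}]$, so that $T(\eta)\le2\tau$. It suffices to prove
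$$T(\eta)\lesssim\eta^{1/3}\lambda.\tag{10}$$
Both upper bounds then follow, the second by splitting the integral at $\eta=e^{-30L}$.

Fix $v,x,C$. Let $t_0$ be the least $t$ such that at least an $\eta$ fraction of $C$ has $\alpha_v(x,y)\le t$. Put $C^*=\{y\in C:\alpha_v(x,y)<t_0\}$, so that $\mu_C(C^*)\le\eta$. By (2), the contribution of $v$ to $\int_{B\ni x}u1_{u<\eta}$ is at most
$$\frac1{|C|}\sum_{y\in C^*}\big(t_0-\alpha_v(x,y)\big)+O(\eta\iota_v).$$

Let $A_C$ be the average of $|\alpha_v(x,\cdot)|+|\alpha_{\bar v}(x,\cdot)|$ over $C$. This function is at most $2A_C$ at some $z\in C\setminus C^*$. By (1),
$$t_0-\alpha_v(x,y)\le\alpha_v(x,z)-\alpha_v(x,y)=\alpha_{\bar v}(x,y)-\alpha_{\bar v}(x,z).$$
Hence
$$t_0-\alpha_v(x,y)\le2A_C+\min\big(\alpha_v^-(x,y),\alpha_{\bar v}^+(x,y)\big).$$
By (7) and (8), the terms $2A_C$ contribute $O(\eta\lambda)$ to $T(\eta)$.

Put $t_v=\eta^{-2/3}\,\mathbb E\alpha_v^-(x,y)+\iota_v\log2$. For each $x$, fewer than $\eta^{1/3}n$ points $y\ne x$ have $\alpha_v(x,y)<-t_v$. Otherwise these points and $x$ would span at least $\eta^{2/3}n^2$ ordered pairs with $\alpha_v^->\eta^{-2/3}\mathbb E\alpha_v^-$, contrary to Markov's inequality. By (7) and the symmetry of $\alpha_v$,
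$$\mathbb E\big[1_{y\in C^*}\min(\alpha_v^-,\alpha_{\bar v}^+)\big]\le\eta t_v+\mathbb E\big[1_{\alpha_v<-t_v}\alpha_{\bar v}^+\big]\lesssim\eta^{1/3}\big(\mathbb E\alpha_v^-+\mu(g_{\bar v})+\iota_v\big).$$
Summing over $v$ proves (10). ∎

## 5. Proof of Proposition 5

Lemma 8 gives $\Xi\lesssim\theta\varepsilon\lambda$. Put $P^0=\{a\in P:\xi(a)\le\Xi/\varepsilon\}$. Then $|P^0|\ge(1-\varepsilon)n$, and Lemma 7 gives
$$\mathcal D(\mu_X)\lesssim\theta\lambda\qquad\text{for }X\subset P^0,\ |X|\ge n^\sigma.\tag{11}$$
Call the pairs counted in the proposition *special*, and suppose that there are more than $\varepsilon n^2$ of them. Put $h_0=\sqrt\theta\,\lambda$.

**Step 1: special pairs have slopes of small height.** For $|X|\ge3$, define
$$S_v(X)=\lim_{R\to\infty}\Big(\log R-\int\psi(\mu_X(B))\Big),$$
where the integral is over all $v$-discs of radius at most $R$. The limit exists by (2). Invariance of the weight gives
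$$S_v(\zeta\bar X+b)=S_{\bar v}(X)+\log|\zeta|_v.$$
The blocks with $1/4\le\beta\le3/4$ have weight $\lesssim\lambda$. So for $X$ as in (11), inequality (9) and Cauchy–Schwarz give $\sum_v|S_v(X)-S_v(P)|\lesssim h_0$.

Write the reflection in the bisector of a red pair $y,y'$ as $z\mapsto\zeta_{yy'}\bar z+b$. It preserves a set $X$ as in (11). Therefore
$$\sum_v\big|\log|\zeta_{yy'}|_v-S_v(P)+S_{\bar v}(P)\big|\lesssim h_0.$$
Fix one such multiplier $\zeta_0$. Then $h(\zeta_{yy'}/\zeta_0)\lesssim h_0$ for every red pair.

If $y,y',y''$ lie on a circle centred at $x$, then $\zeta_{yy'}=(y-x)(y'-x)/|y-x|^2$. Consequently,
$$\frac{y-x}{\bar y-\bar x}=\frac{\zeta_{yy'}\zeta_{yy''}}{\zeta_{y'y''}}.$$
Give each point $y$ the coordinates $(z,w)=(y,\zeta_0\bar y)$. For each special pair, the ratio of the two coordinate differences has height $\lesssim h_0$.

**Step 2: three centres.** By convexity, there are distinct points $x_1,x_2,x_3$ and a set $Y\subset P^0$ of size at least $\varepsilon^3n/2$ such that every pair $(x_i,y)$ with $y\in Y$ is special.

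A curve of bounded degree contains only $O(n/k)$ points of $Y$. Indeed, $Y$ is covered by at most $n/k$ circles centred at $x_1$, and likewise for $x_2$. Each circle of the first family meets the curve in $O(1)$ points, unless it is one of the curve's $O(1)$ components. Such a component meets each circle of the second family in at most two points.

Remove from $Y$ the points on the line $x_1x_2$. Then $|Y|\ge\varepsilon^3n/4$, and $Y$ lies on no curve of degree at most $3\cdot727$.

Let $x_i$ have coordinates $(z_i,w_i)$, and put $\zeta_i=(z-z_i)/(w-w_i)$. On $Y$, the values of these functions have height $\lesssim h_0$. For $s\in\{1,727\}$, consider relations
$$\sum\big(c_i\zeta_i^s+c_i'\zeta_j^s\zeta_l^s\big)=0\quad\text{on }Y,\tag{12}$$
where the sum is over cyclic permutations $(i,j,l)$ of $(1,2,3)$.

After clearing denominators, (12) must be a polynomial identity in $z,w$. Set $w=w_1$ and divide by $(z-z_1)^s$. We obtain a linear relation among $1,(z-z_3)^s,(z-z_2)^s$ whose coefficients are nonzero multiples of $c_1,c_2',c_3'$.

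For $s=727$, these three polynomials are independent. By symmetry, (12) has only the zero solution.

For $s=1$, any two of them are independent. By symmetry, if one coefficient in (12) vanishes then all six do. So the solution space has dimension at most one. The three lines $x_iy$ are concurrent, and expanding the corresponding determinant gives the nonzero solution
$$c_i=z_j-z_l,\qquad c_i'=w_j-w_l.\tag{13}$$

**Step 3: $h_0\gtrsim1$.** Take the prime $s=727>6!$. By Step 2, there are six points of $Y$ such that the matrix $(m_{ij})$ with rows
$$(\zeta_1,\ \zeta_2,\ \zeta_3,\ \zeta_2\zeta_3,\ \zeta_3\zeta_1,\ \zeta_1\zeta_2)$$
satisfies $\det(m_{ij}^s)\ne0$. By (13), $\det(m_{ij})=0$. As polynomials, $\det(m_{ij}^s)\equiv\det(m_{ij})^s\pmod s$. Hence
$$|\det(m_{ij}^s)|_v\le b_v\prod_{i,j}\max(1,|m_{ij}|_v)^s,$$
where $b_v=|s|_v$ at finite places and $b_v=720$ at archimedean places. The product formula gives $\log(727/720)\le s\sum h(m_{ij})\lesssim h_0$.

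**Step 4: $\lambda\lesssim h_0$.** By uniqueness, the vector (13) is proportional to a vector of $5\times5$ minors formed from rows as above. So the ratios of its entries have height $\lesssim h_0$.

For $y\in Y$ we have $\zeta_1\ne\zeta_2$. Solving $z-z_i=\zeta_i(w-w_i)$ for $i=1,2$ gives $h((z-z_1)/(z_2-z_1))\lesssim h_0$. Thus $H\lesssim h_0$ for all triples from $Y$.

Put $\nu=\mu_Y$, and let $p_Y(B)$ be the probability that a random pair of distinct points of $Y$ lies in $B$. Lemma 3 gives $\int p=\int p_Y$, so
$$\lambda=\int\big(p\,(2-\beta)-p_Y\big).$$
We claim that, for every block,
$$p\,(2-\beta)-p_Y\lesssim p_Y(1-\nu(B))+(\nu(B)-\beta)^21_{\beta\ge\beta_0}+\beta^21_{\beta<\beta_0}.$$

If $\nu(B)\ge1/2$, the left side is at most $1-p_Y\le2(1-\nu(B))$, and $p_Y\gtrsim1$. Suppose instead that $\nu(B)<1/2$, and bound the left side by $2\beta^2$. If $B$ is small, the third term suffices. If $B$ is not small and $\nu(B)<\beta/2$, the second term suffices. In the remaining case $|B\cap Y|\ge2$, so $p_Y\ge\nu(B)^2/2$ and the first term suffices.

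Integrating gives $\lambda\lesssim h_0+\mathcal D(\nu)+\Xi\lesssim\sqrt\theta\,\lambda$. This is impossible for small $\theta$. ∎

## 6. Two estimates for nearly all pairs

View $a\in P$ as the point $(a,\bar a)\in\mathbb C^2$. Let $c_0\le1/100$ be a small positive absolute constant. Call an irreducible curve *heavy* if it has degree at most $n^{c_0}$ and contains at least $n^{1-c_0}$ points of $P$.

By Bézout's theorem and inclusion–exclusion, there are at most $2n^{c_0}$ heavy curves. At most $2n^{4c_0}$ points lie on two of them. Using Lemma 4, fix $c_0$ so small that
$$\text{heavy curves of degree}\ge4\text{ contain at most }n^{1.9}\text{ collinear triples of distinct points of }P\text{ in total.}\tag{14}$$

Put $q=8\sigma/c_0$, so that $qL\lesssim\theta$. A property holds for *nearly all* pairs if it fails for at most $n^{2-3\sigma}$ ordered pairs.

**Lemma 9.** *Every $\Gamma\subset P\times P$ with $|\Gamma|\ge n^{2-4\sigma}$ supports a probability measure $\pi$ whose marginals $\pi_1,\pi_2$ have atoms at most $n^{c_0/2-1}$ and satisfy*
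$$\pi(X\times X)\le(\pi_1(X)\pi_2(X))^{1-q}\qquad(X\subset P).$$

*Proof.* Put $s=1/(1-q)$. Maximize $I=n^{-2}\sum_{(a,b)\in\Gamma}f_1(a)f_2(b)$ over nonnegative functions with $\mu(f_1^s)=\mu(f_2^s)=1$. Constant functions show that $I\ge n^{-4\sigma}$. Equality in Hölder's inequality gives
$$If_1(a)^{s-1}=\frac1n\sum_{b:(a,b)\in\Gamma}f_2(b)\le1,$$
and symmetrically for $f_2$.

Put $\pi(a,b)=f_1(a)f_2(b)/(In^2)$ on $\Gamma$. Then $\pi_i(a)=f_i(a)^s/n\le I^{-1/q}/n\le n^{c_0/2-1}$. The last assertion follows from maximality, applied to the normalizations of $f_11_X$ and $f_21_X$. ∎

For such a measure we write $\nu=(\pi_1+\pi_2)/2$. Lemma 7 applies to $\nu$, and $\pi(X\times X)\le\nu(X)^{2-2q}$.

### 6.1 Correlation in large blocks

**Lemma 10.** *Let $e^{-O(L)}\le\eta\le1/2$, and put*
$$\kappa_\eta(a,b)=\int_{\beta\ge\eta}(1_B(a)-\beta)(1_B(b)-\beta).$$
*Then $|\kappa_\eta|\lesssim\lambda/\eta$ everywhere, and nearly all pairs satisfy*
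$$\kappa_\eta(a,b)\lesssim\xi(a)+\xi(b)+\theta\Lambda(\eta)+\omega.$$

*Proof.* All integrals here are over $\beta\ge\eta$. Let $\tilde B=B\cap P$ if $\beta\le1/2$, and $\tilde B=P\setminus B$ otherwise. Replacing $B$ by $\tilde B$ and $\beta$ by $\mu(\tilde B)$ does not change $\kappa_\eta$.

We have $\int\mu(\tilde B)^2\le2\Lambda(\eta)$. Averaging (6) over the other two points of a triple gives $\int1_{\tilde B}(a)\lesssim\lambda/\eta$ for each $a$. This proves the first assertion.

Suppose that the second assertion fails for a large implied constant. Apply Lemma 9 to the offending pairs. Then
$$\pi(\kappa_\eta)\le\int(\nu(B)-\beta)^2+\int\big(\nu(\tilde B)^{2-2q}-\nu(\tilde B)^2\big).$$
Blocks with $\nu(\tilde B)\le\eta^2e^{-20L}$ contribute at most $\eta e^{-10L}\int\nu(\tilde B)\lesssim\omega$ to the last integral. On the other blocks, $\nu(\tilde B)^{-2q}=1+O(\theta)$, so they contribute $\lesssim\theta(\mathcal D(\nu)+\Lambda(\eta))$.

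Lemma 7 now gives $\pi(\kappa_\eta)\lesssim\nu(\xi)+\theta\Lambda(\eta)+\omega$. This contradicts the choice of the pairs. ∎

### 6.2 Greatest common divisors

For $a\ne b$, put
$$N_v(a,b)=\max\big(\alpha_v(a,b),\alpha_{\bar v}(a,b)\big),\qquad V(a,b)=\sum_vN_v^-(a,b).$$
Thus $V(a,b)$ is the logarithmic greatest common divisor of $a-b$ and $\bar a-\bar b$, measured against the scales $r_v$. By (8), $V\lesssim\lambda$. Put $\eta_0=e^{-400L}$.

**Lemma 11.** *Nearly all pairs of distinct points that do not lie on a common heavy curve satisfy*
$$V(a,b)\lesssim\xi(a)+\xi(b)+\Lambda(\eta_0)+1+\omega.$$

*Proof.* Suppose that this fails for a large implied constant. Discard the points lying on two heavy curves. Group the other points by their heavy curve, using singletons for points on none. A random two-colouring of the groups retains, on average, a quarter of the offending pairs as pairs from the first colour to the second.

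Apply Lemma 9 to the retained pairs. The supports of $\pi_1$ and $\pi_2$ are disjoint, and no heavy curve meets both. It suffices to prove
$$\pi(V)\lesssim\nu(\xi)+\Lambda(\eta_0)+1+\omega.\tag{15}$$

**Cells.** For a place $v$ and $t>0$, a *cell* is a set $Q=B\cap B'\cap P$. Here $B$ is a $v$-disc of radius $r_ve^{-t}$ and $B'$ is a $\bar v$-disc of radius $r_{\bar v}e^{-t}$. Weight cells by $dt$ times the two fixed-radius measures of Section 2, summed over $v$. Each fixed-radius measure covers every point with total weight one.

By (2), the cells containing $a$ and $b$ have weight $V(a,b)+O(1)$. Hence
$$\pi(V)=\int\pi(Q\times Q)\,dQ+O(1).$$
For $a\notin Y\subset P$, let $U(a,Y)$ be the weight of the cells that contain $a$ and meet $Y$.

**A determinant inequality.** Let $\mathbf m_D(a)$ be the vector of monomials in $a,\bar a$ of degree at most $D$. Suppose that $\mathbf m_D(Y)$ spans a space of dimension at most $j$. Suppose also that $\mathbf m_D(a_1),\dots,\mathbf m_D(a_l)$ are independent modulo that space, where $l\le j$. Then
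$$\sum_{i\le l}U(a_i,Y)\lesssim jD\lambda.\tag{16}$$

To prove this, take the exterior product of these $l$ vectors with a basis chosen from $\mathbf m_D(Y)$. It is nonzero, so its logarithmic norms have nonnegative sum over $v$. We use maximum norms at finite places and Euclidean norms at archimedean places. The norm of the product is then at most the product of the norms.

Each vector satisfies
$$\|\mathbf m_D(a)\|_v\le\big(e^{O(\iota_v)}\max(1,|a|_v,|a|_{\bar v})\big)^D.$$
By (6), the logarithms of these bounds sum to $O(jD\lambda)$. At each place separately, we may subtract from $\mathbf m_D(a_i)$ any vector $\mathbf m_D(b)$ with $b\in Y$, without changing the product. If $\max(|a_i-b|_v,|a_i-b|_{\bar v})<1$, Taylor expansion improves the displayed bound by this factor. Therefore
$$\sum_{i\le l}\sum_v\max_{b\in Y}\log^+\frac1{\max(|a_i-b|_v,|a_i-b|_{\bar v})}\lesssim jD\lambda.$$
By (2) and (8), $U(a_i,Y)$ exceeds the inner sum by at most $O(\lambda)$. This proves (16).

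**The sieve.** We claim that, for integers $2\le D\le n^{c_0/20}$,
$$\int_{\nu(Q)\le D^{-20}}\pi_1(Q)\pi_2(Q)\,dQ\lesssim\lambda/D.\tag{17}$$

Successively choose irreducible curves of degree at most $D$, each carrying at least $D^{-2}$ of the $\pi_1$-mass not yet covered, until none remains. Their union $\mathcal Z$ has degree at most $D^3$. The bound on the atoms of $\pi_1$ shows that each chosen curve is heavy. So $\mathcal Z$ misses the support of $\pi_2$.

For $b$ in that support, (16) in degree $D^3$ gives $U(b,\mathcal Z\cap P)\lesssim D^9\lambda$. Thus $\pi_1(Q\cap\mathcal Z)\pi_2(Q)$ contributes $O(D^{-11}\lambda)$ to (17).

Put $X=\operatorname{supp}\pi_1\setminus\mathcal Z$. Every curve of degree at most $D$ meets $X$ in $\pi_1$-mass at most $1/D$. Let $Y$ consist of $j=\lfloor D^2/4\rfloor$ independent samples from $\pi_2$. Choose $a_1,\dots,a_j\in X$ in turn. Each maximizes $U(\cdot,Y)$ among the points whose vectors $\mathbf m_D$ lie outside the span of $\mathbf m_D(Y)$ and the vectors already chosen. Stop early if there is no such point.

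The final span has dimension at most $2j<\binom{D+2}2$. So the points of $X$ whose vectors lie in it are on a curve of degree at most $D$. They have mass at most $1/D$, and each satisfies $U(a,Y)\lesssim j\lambda$. If any other point $a\in X$ exists, then all $j$ choices were made, and (16) gives $U(a,Y)\le\min_iU(a_i,Y)\lesssim D\lambda$. Hence
$$\sum_{a\in X}\pi_1(a)U(a,Y)\lesssim D\lambda.$$
A cell in (17) meets $Y$ with probability at least $j\pi_2(Q)/2$. Averaging over $Y$ and dividing by $j$ proves (17).

**Cells of small mass.** Let $n^{-c_0}\le u\le2\eta_0$. The cells with $u/2<\nu(Q)\le u$ have total weight $\lesssim\lambda/u^2$. Indeed, each contains a $\nu\times\nu$ pair of distinct points with probability $\gtrsim u^2$, and $V\lesssim\lambda$.

By Lemma 9, Hölder's inequality, and (17) with $D=\lfloor u^{-1/20}\rfloor$, their contribution to $\int\pi(Q\times Q)\,dQ$ is
$$\lesssim(\lambda u^{1/20})^{1-q}(\lambda u^{-2})^q\le\lambda u^{1/40}.$$
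Summing dyadically gives $O(\omega)$. The cells containing at least two points have total weight $\lesssim n^2\lambda$. So the same argument bounds the contribution of $\nu(Q)\le n^{-c_0}$ by a constant times $(\lambda n^{-c_0/20})^{1-q}(n^2\lambda)^q\lesssim\omega$.

**Cells of large mass.** If $\nu(Q)>2\eta_0$, then $\pi(Q\times Q)\lesssim\nu(Q)^2$. For fixed $B$, the integral of $\nu(B\cap B')^2$ over $B'$ is at most $\nu(B)^2$.

The relevant discs $B$ have $\nu(B)>2\eta_0$. They also have $\beta\le1/2$, since their radius is less than $r_v$. For these discs,
$$\nu(B)^2\lesssim(\nu(B)-\beta)^2+\beta^2(1-\beta)1_{\beta\ge\eta_0}.$$
They contribute $\lesssim\mathcal D(\nu)+\Lambda(\eta_0)$. Lemma 7 completes the proof of (15). ∎

## 7. Circles are not equidistributed

**Lemma 12.** *If the absolute constants $\delta,\rho>0$ are small enough, the following holds. For $e^{-O(L)}\le\eta\le1/4$, put*
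$$\mathrm{Var}=\mathbb E\Big[1_{\rm rich}\int_{\beta\ge\rho\eta}(\mu_C(B)-\beta)^2\Big].$$
*Then $\Lambda(\eta)+1\lesssim\mathrm{Var}+G$.*

*Proof.* For $\nu=\mu$ or $\nu=\mu_C$, define
$$T_v(x,\nu)=\lim_{R\to\infty}\Big(\log R-\int\psi(\nu(B))\Big),$$
where the integral is over all $v$-discs containing $x$ of radius at most $R$.

By (2), this is the mean of the middle third of the distribution of $\log|y-x|_v$ under $\nu$, up to $O(\iota_v)$. Write $d_v(x,y)$ for the quantity in (1). It is constant on $C$, so
$$T_v(x,\mu_C)+T_{\bar v}(x,\mu_C)=d_v(x,y)+O(\iota_v).$$

Put $f_v(x)=T_v(x,\mu)+T_{\bar v}(x,\mu)$. Let $e_v(x,y)$ be the integral of $|\psi(\mu_C(B))-\psi(\beta)|$ over the $v$-discs containing $x$ with $\beta\ge\rho\eta$, plus the same integral for $\bar v$. Since $\psi(\beta)=0$ on the omitted discs,
$$d_v(x,y)\le f_v(x)+e_v(x,y)+O(\iota_v).\tag{18}$$

Let $s_v(x)$ be the least radius of a closed $v$-disc centred at $x$ with $\mu$-mass at least $\rho\eta$. Call $(x,y)$ *$v$-tame* if at most a third of $C(x,y)$ lies in the corresponding open disc, and the same holds for $\bar v$. For each $x$, at most $6\rho\eta n$ pairs $(x,y)$ are not $v$-tame.

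For a tame pair, (2) shows that the discs at $v$ or $\bar v$ containing $x$ with $\beta<\rho\eta$ and $\mu_C(B)>1/3$ have weight $O(\iota_v)$. Hence tame pairs also satisfy
$$d_v(x,y)\ge f_v(x)-e_v(x,y)-O(\iota_v).\tag{19}$$

Call a triple of distinct points $(x,y,z)$ *$v$-admissible* if $(x,y),(y,x),(x,z),(y,z)$ are rich and the first two are $v$-tame. Let $\Sigma$ be the sum of $e_v$ over these four pairs. We claim that admissible triples satisfy
$$H_v(x,y;z)\le\Sigma+A_0\iota_v,\tag{20}$$
with $A_0$ absolute and independent of $\delta,\rho$.

Put $S=\log|(z-x)/(y-x)|_v$. By (3), we may assume $S>\iota_v$. Then $\log|(z-y)/(y-x)|_v\ge S-O(\iota_v)$. Apply (18) and (19), first with centre $x$ and then with centre $y$. They show that both $\log|z-x|_{\bar v}$ and $\log|z-y|_{\bar v}$ are at most
$$\log|y-x|_{\bar v}-S+\Sigma+O(\iota_v).$$
The triangle inequality at $\bar v$ gives $S\le\Sigma+O(\iota_v)$, which proves (20).

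Put $\mathcal E=\sum_v\mathbb E[1_{\rm rich}e_v]$. By (9) and Cauchy–Schwarz,
$$\mathcal E\lesssim\mathrm{Var}+\sqrt{\Lambda(\eta)\,\mathrm{Var}}.\tag{21}$$

We first show that $\mathcal E\gtrsim1$. By (4), there is an absolute $M$ such that, at each archimedean place, every $M$-set contains a triple with $H_v\ge A_0+1$. Choose $\delta$ and $\rho$ to be small multiples of $M^{-2}$. With probability at least $1/2$, all ordered pairs in a random $M$-subset are then rich and $v$-tame. By (20), $\mathbb E[1_{\rm rich}e_v]\ge1/(2M^2)$. Now sum over the archimedean places.

Next fix a block $B$ at $v$ with $\beta\ge\eta$. Consider the triples from $P$ with $x,y\in B$ and $z\notin B$. They have $\mu^3$-measure $\beta^2(1-\beta)$. The fractions of them that fail each admissibility condition are at most:

- $1/(\eta n)$, for $x=y$;
- $12\rho$, for failure of tameness;
- $12\delta$, for $(x,z)$ or $(y,z)$ not being rich, by (5);
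- $2\delta+2(\Phi(P)-\Phi(B\cap P))$, for $(x,y)$ or $(y,x)$ not being rich.

Integrate over $B$ and apply (20). For small $\delta,\rho$ we obtain $\Lambda(\eta)\lesssim G+\mathcal E+1$. Since $\mathcal E\gtrsim1$, this gives $\Lambda(\eta)+1\lesssim G+\mathcal E$. The lemma follows from (21). ∎

## 8. Proof of Proposition 6

Suppose that the proposition fails. Call the random triple $(x,y,y')$ *good* if $(x,y)$ is rich, $y'\ne y$, and the bisector $\ell$ of $y,y'$ has $R_P(\ell)<n^{2\sigma}$. The probability that the triple is rich but not good is at most $2e^{-\Delta}$.

Put $\Lambda^*(\eta)=\Lambda(\eta)+1+\omega$. This lies between $\omega$ and $O(e^{10L}\omega)$. Hence some $\eta=\eta_0\rho^j$ with $0\le j\le20L$ satisfies $\Lambda^*(\rho\eta)\le2\Lambda^*(\eta)$. Fix this $\eta$.

**Step 1: large blocks.** Each good triple has probability at most $1/(kn(n-1))$. Its centre lies on $\ell$, which contains fewer than $n^{2\sigma}$ points of $P$. So each pair $(y,y')$ arises from a good triple with probability at most $n^{2\sigma-2}$. The exceptional pairs in Lemma 10 therefore arise from good triples with probability at most $n^{-\sigma}$.

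Given $x$ and $C$, the points $y,y'$ are independent and uniform on $C$. Using both parts of Lemma 10,
$$\mathrm{Var}=\mathbb E\big[1_{\rm rich}\kappa_{\rho\eta}(y,y')\big]\lesssim\Xi+\theta\Lambda^*(\eta)+\omega.$$
For small $\theta$, Lemma 12 now gives
$$\Lambda^*(\eta)\lesssim\Xi+G+\omega.\tag{22}$$

**Step 2: the loss is controlled by a greatest common divisor.** For a good triple, put $t=(y-x)/(y-y')$. By (3), $H(x,y;y')=h(t)+O(1)$.

Since $|y-x|=|y'-x|$, we have $t+\bar t=1$. So if $\log|t|_v>\iota_v$, then $\log|t|_{\bar v}\ge\log|t|_v-O(\iota_v)$. At such a place,
$$N_v(y,y')\le N_v(x,y)-\log|t|_v+O(\iota_v).$$
Thus $\log^+|t|_v\le N_v^+(x,y)+N_v^-(y,y')+O(\iota_v)$ at every place. By (7),
$$H(x,y;y')\le V(y,y')+2g(x)+2g(y)+O(1).\tag{23}$$

If $x'\ne x$ is another point of $P\cap\ell$, then $y-y'=ib(x-x')$ for some nonzero real $b\in K$. Hence $N_v(y,y')=N_v(x,x')+\log|b|_v$. The product formula and (7) give
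$$V(y,y')\le V(x,x')+2g(y)+2g(y')+O(1).\tag{24}$$

**Step 3: a second centre.** On the good event, let $x'$ be an independent copy of $x$, conditional on $(y,y')$ and on goodness. All probabilities in this step include the good event. We have $x'\in P\cap\ell$, and the law of $x'$ is dominated by $\mu$.

The pairs $(y,y')$ that arise with probability less than $1/(\sqrt k\,n(n-1))$ have total probability at most $k^{-1/2}$. For every other pair, the conditional atoms of $x'$ are at most $k^{-1/2}$. In particular, $x'=x$ has probability at most $2k^{-1/2}$.

A pair $x\ne x'$ determines $\ell$, and fewer than $n^{2\sigma}$ ordered pairs $(y,y')$ have this bisector. So each pair $(x,x')$ of distinct points has probability at most $n^{2\sigma-2}$.

We check that $x,x'$ rarely lie on a common heavy curve. The probability that $x$ lies on two heavy curves is $O(n^{4c_0-1})$. Suppose that it lies on exactly one, $\gamma$. The line $\ell$ is not heavy, so $\gamma\ne\ell$. There are two cases.

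- If $|\gamma\cap\ell\cap P|\le3$, the bound on conditional atoms applies. This case, with $x'\in\gamma$, has probability $O(k^{-1/2})$.
- Otherwise $\deg\gamma\ge4$. If $x'\in\gamma\setminus\{x\}$, then $x,x'$ extend to a collinear triple of points of $P$ on $\gamma$. By (14), this has probability $O(n^{2\sigma-0.1})$.

Thus $(x,x')$ satisfies the bound in Lemma 11, except on an event of probability $O(k^{-1/2}+n^{-\sigma})$. On that event, and on rich triples that are not good, use $H\lesssim\lambda$. Combining (23), (24), (7) and (22) gives
$$\tau\lesssim\Xi+\Lambda^*(\eta)\lesssim\Xi+G+\omega.$$

**Step 4: the contradiction.** The upper bound in Lemma 8 now gives
$$G\lesssim\frac L\Delta(\Xi+G+\omega)=\frac{\theta^2}{L^2}(\Xi+G+\omega).$$
Absorb the term $G$ on the right, and apply the lower bound in Lemma 8:
$$\frac\theta{L^2}(\Xi+\omega)\lesssim G\lesssim\frac{\theta^2}{L^2}(\Xi+\omega).$$
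Since $\omega>0$, this is impossible for small $\theta$. This proves Proposition 6, and with it Theorems 1 and 2. ∎
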